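\documentclass[twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Orbit}{\mathcal{O}}
\DeclareMathOperator{\Opt}{Opt}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{qstn}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Typical Rotation Sets of H\"older Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

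\begin{abstract}
Let $(X,T)$ be a subshift of finite type or a linear expanding map of the circle. We prove that, for a prevalent H\"older potential $F:X\to\R^d$, the invariant measures over any one face of the rotation set live on a subshift with at most $(d-1)n+O(\log^3 n)$ words of length $n$. The slope $d-1$ is attained on an open set of potentials. For $d=2$ it is the slope of the Sturmian subshifts that form the boundary of the fish. We also show that the union of these subshifts has polynomial complexity, which answers a question of Bochi, and that the directions which do not expose a periodic corner have box dimension at most $d-2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a continuous map of a compact metric space $X$, and write $\cM_T$ for its set of invariant probability measures. The \emph{rotation set} of a continuous potential $F:X\to\R^d$ is the compact convex set
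$$
R(F)=\left\{\int F\dd\mu:\mu\in\cM_T\right\}.
$$
Its boundary is governed by ergodic optimization. For $f\in C(X)$, put $\beta(f)=\max_{\mu\in\cM_T}\int f\dd\mu$. The measures that attain $\beta(f)$ are called \emph{maximizing}, and the closure of the union of their supports is the \emph{Mather set} $M(f)$. The face of $R(F)$ with outer normal $v\in\Sph$ comes from the maximizing measures of $v\cdot F$. So the dynamics behind $\partial R(F)$ takes place on the sets
$$
M_v=M(v\cdot F),\qquad E(F)=\overline{\bigcup_{v\in\Sph}M_v}.
$$
We say that $v$ \emph{exposes a periodic corner} if $v$ is interior to the normal cone of $R(F)$ at a point $\int F\dd\mu$ with $\mu$ supported on a periodic orbit.

Over a transitive subshift of finite type (SFT), locally constant potentials give polytopes \cite{Zi}, while continuous potentials give all convex bodies if the subshift is infinite \cite{KW}. Pavez-Molina \cite{PM} showed that a generic continuous potential then gives a strictly convex body with $C^1$ boundary.

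For regular potentials the guiding example is \emph{the fish}, the rotation set of $F(x)=(\cos2\pi x,\sin2\pi x)$ over the doubling map. Bousch \cite{Bo} proved that its sets $M_v$ are Sturmian. Each is a periodic orbit, or else has complexity $p(M_v,n)=n+1$, where $p(M,n)$ denotes the number of words of length $n$ in a subshift $M$. All directions outside a set of dimension zero expose periodic corners, and $E(F)$ has cubic complexity. Bochi \cite[Section 2]{B} suggested that the concentration of curvature at corners is typical for regular potentials, and asked whether $E(F)$ typically has zero entropy. Related questions close \cite{PM}.

The case $d=1$ is the typical periodic optimization problem of Hunt and Ott \cite{HO}. Contreras \cite{Co} proved that the Mather set of a generic Lipschitz function is a periodic orbit. Following \cite{BZ,DLZ}, Hao, Koval and Li \cite{HKL} recently proved the same for prevalent Lipschitz functions on an SFT. Gao, Shen and Zhang \cite{GSZ} obtained periodicity at almost every parameter of a generic smooth family over an analytic expanding circle map. For $d\ge2$, such theorems describe $M_v$ for \emph{almost every} $v$. They do not reach the remaining directions, where all the aperiodic measures of the fish occur. For analytic data on the circle, Gao and Shen \cite{GS} showed that all maximizing measures have zero entropy unless the potential is cohomologous to a constant. For typical H\"older potentials, to our knowledge, not even zero entropy was known in every direction.

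Our main theorem describes all directions at once. Let $\sigma$ be the normalized surface measure on $\Sph$, and let $B_\eps(\cdot)$ denote $\eps$-neighbourhoods in $\Sph$.

\begin{thm}\label{main}
Let $(X,T)$ be a one-sided SFT, or the map $x\mapsto bx$ of $\R/\Z$ for an integer $b\ge2$. Let $\alpha\in(0,1]$ and $d\ge1$. For a prevalent $F\in C^\alpha(X,\R^d)$, the set $E(F)$ is conjugate to a subshift, and there is $C>0$ such that:
\begin{enumerate}
\item For every $v\in\Sph$ and every $n\ge2$,
$$p(M_v,n)\le(d-1)n+C(\log n)^3.$$
\item $p(E(F),n)\le Cn^{N}$ for all $n\ge1$, where $N$ depends only on $d$.
\item The set $\Sigma$ of directions $v$ for which $M_v$ is not a single periodic orbit satisfies $\sigma(B_\eps(\Sigma))\le C\eps|\log\eps|^{60}$ for $0<\eps<\frac12$. Every $v\notin\overline\Sigma$ exposes a periodic corner.
\item Every point of $\partial R(F)$ is the integral of $F$ with respect to exactly one invariant measure. Each $M_v$ carries at most $d$ ergodic measures, and the corresponding face is a simplex.
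\end{enumerate}
\end{thm}

Prevalence is the infinite-dimensional version of ``Lebesgue almost every'' (see Section \ref{prelim}). On the circle, complexities are computed through any conjugacy of $E(F)$ with a subshift. A change of conjugacy shifts the argument $n$ by a bounded amount, so it affects only $C$.

Part (2) answers Bochi's question for these systems and potentials. By (3), the set $\Sigma$ has upper box dimension at most $d-2$. For $d=1$ it is empty, which gives a new proof of the prevalent periodicity in \cite{HKL}. For $d=2$ every aperiodic Mather set closely resembles those of the fish:

\begin{coro}\label{planar}
In the setting of Theorem \ref{main}, let $d=2$. For a prevalent $F$ and every $v$, the set $M_v$ is one of the following:
\begin{enumerate}
\item[(a)] a periodic orbit;
\item[(b)] the union of two periodic orbits;
\item[(c)] a minimal, uniquely ergodic subshift with $n+1\le p(M_v,n)\le n+C(\log n)^3$ for $n\ge2$, measurably isomorphic to a rotation of a compact abelian group.
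\end{enumerate}
In case (c), $p(M_v,n)-n$ is eventually constant, unless for infinitely many $n$ some word of length $n$ in $M_v$ has a period at most $C\log n$.
\end{coro}

Weaker bounds hold in the sense of Baire category.

\begin{coro}\label{generic}
In the setting of Theorem \ref{main}, a generic $F\in C^\alpha(X,\R^d)$ has the following properties. The set $E(F)$ is conjugate to a subshift of zero entropy, $\liminf_n\sup_v p(M_v,n)/n\le d-1$, almost every direction exposes a periodic corner, and part (4) of the theorem holds.
\end{coro}

The slope in Theorem \ref{main} cannot be lowered, and the strict convexity of the fish is not typical.

\begin{thm}\label{sharp}
In the setting of Theorem \ref{main}, suppose that $T$ has positive entropy and $d\ge2$. Each of the following holds on a non-empty open subset of $C^\alpha(X,\R^d)$:
\begin{enumerate}
\item for some $v$ and some $C$, the set $M_v$ is conjugate to a subshift with at least $(d-1)n-C$ words of each length $n$;
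\item $\partial R(F)$ contains a simplex of dimension $d-1$.
\end{enumerate}
\end{thm}

Thus, for H\"older potentials, \cite[Question 5.4]{PM} on strict convexity has a negative answer. As for \cite[Question 5.5]{PM}, corners generically account for a full measure set of normals, but they are not generically dense in the boundary. Proposition \ref{unique} answers \cite[Question 5.1]{PM}, on the uniqueness property, for every dynamical system.

The proof of Theorem \ref{main} has two ingredients. The first is probabilistic (Section \ref{isol}): in every direction, the nearly maximizing periodic measures are determined by only $d-1$ frequencies. It implies that at most $d$ independent cycles of the $n$-th Rauzy graph of $M_v$ survive a small increase of $n$. The second is combinatorial (Section \ref{count}): cycles rarely fail to survive. Hence most Rauzy graphs have at most $d$ independent cycles, which means that $p(M_v,n)-p(M_v,n-1)\le d-1$ for most $n$.

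\section{Preliminaries}\label{prelim}

A Borel subset $S$ of a Banach space is \emph{shy} if some compactly supported probability measure vanishes on all translates of $S$. A set is \emph{prevalent} if its complement lies in a shy set. Prevalent sets are dense, and countable intersections of them are prevalent \cite{HSY}. If a bounded linear map has a bounded linear right inverse, then preimages of prevalent sets are prevalent: push the measure forward by the right inverse. Such a map is open, so preimages of residual sets are residual.

An SFT carries a metric $\dist(x,y)=\theta_0^m$, where $\theta_0\in(0,1)$ is arbitrary and $m$ is the length of the longest common prefix. Put $\theta=\theta_0^\alpha$. The H\"older constant $|f|_\theta$ is the least number such that $|f(x)-f(y)|\le|f|_\theta\,\theta^m$ whenever $x$ and $y$ share their first $m\ge0$ letters. The norm of $C^\alpha$ is $\|f\|=\|f\|_\infty+|f|_\theta$. We write $\mu(f)=\int f\dd\mu$ and $f^{(n)}=f+\dots+f\circ T^{n-1}$, and $[w]$ is the cylinder of a word $w$.

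Unless stated otherwise, $X$ is an SFT on the alphabet $\{0,\dots,A-1\}$, with $A\ge2$, defined by forbidding words of length two. Every SFT is bi-Lipschitz conjugate to one of this form. We do not assume transitivity, so we include a proof of the Ma\~n\'e Lemma \cite{Sa,Bo}.

\begin{lemma}\label{mane}
There is $K_0>0$ such that every $f\in C^\alpha(X)$ admits a function $h$ with
\begin{equation}\label{subaction}
\|h\|\le K_0|f|_\theta,\qquad \bar f:=f+h-h\circ T-\beta(f)\le0 .
\end{equation}
The same holds for $x\mapsto bx$ on the circle.
\end{lemma}

\begin{proof}
Assume $\beta(f)=0$, so that $\|f\|_\infty\le|f|_\theta$. If $y_0=y_n$, comparison with the periodic point $(y_0\dots y_{n-1})^\infty$ gives $f^{(n)}(y)\le|f|_\theta/(1-\theta)$. Any orbit segment splits into at most $A$ such loops and $A$ single steps: go to the last occurrence of the current letter, take one step, and repeat. Hence
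$$h(x)=\sup\{f^{(n)}(y):n\ge0,\ T^ny=x\}$$
lies between $0$ and $2A|f|_\theta/(1-\theta)$. Clearly $h\circ T\ge h+f$. Points with the same first letter can be preceded by the same words, which bounds $|h|_\theta$.

On the circle use the same formula. Every closed $b$-adic interval of length $b^{-n}$ contains a fixed point of $T^n$, which bounds $h$. Pairing preimages along inverse branches bounds its H\"older constant.
\end{proof}

Let $M\subset X$ be non-empty and closed, with $TM=M$, and let $\cL_n(M)$ be its set of words of length $n$. For $n\ge1$, the \emph{Rauzy graph} $\cG_n(M)$ has vertex set $\cL_{n-1}(M)$ and edge set $\cL_n(M)$. Each edge goes from its prefix to its suffix. Let $Z_n(M)$ be the space of \emph{circulations}, that is, real functions on the edges with equal inflow and outflow at each vertex. If the graph has $\kappa_n\ge1$ connected components, then
\begin{equation}\label{euler}
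\dim Z_n(M)=p(M,n)-p(M,n-1)+\kappa_n .
\end{equation}

We call $M$ a \emph{ground set} of $f$ if every edge of every $\cG_n(M)$ lies on a directed cycle, and $\bar f$ vanishes on $M$ for some $h$ satisfying \eqref{subaction}. The Mather set is a ground set. Indeed, it is the support of a single maximizing measure $\mu$, obtained as a countable convex combination. Then $\mu(\bar f)=0$, and $w\mapsto\mu[w]$ is a strictly positive circulation on each Rauzy graph. Note also that every invariant measure on a ground set is maximizing.

\begin{lemma}\label{closing}
Let $M$ be a ground set of $f$ and let $n\ge2$. The indicator functions of simple directed cycles span $Z_n(M)$. Each such cycle is traced by a periodic orbit of $X$ of period at most $p(M,n)$, whose invariant measure $\mu$ satisfies
$$\mu(f)\ge\beta(f)-K_1|f|_\theta\,\theta^n .$$
Here $K_1$ depends only on $X$ and $\theta$.
\end{lemma}

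\begin{proof}
The sum of all simple directed cycles is strictly positive. So every circulation is a difference of two non-negative ones, and these decompose into simple directed cycles. Going around a cycle forever spells a periodic point, which lies in $X$ because $n\ge2$. Every point of its orbit shares its first $n$ letters with a point of $M$. Thus $\bar f\ge-|\bar f|_\theta\,\theta^n$ on the orbit, and $|\bar f|_\theta\le K_1|f|_\theta$ by \eqref{subaction}.
\end{proof}

\section{Isolation Lemma}\label{isol}

Random series of locally constant functions were brought into this subject in \cite{BZ}, and \cite{HKL} compares two orbits relative to how close they are. We use both ideas. The lemma below is a higher-order version of the isolation lemma of \cite{MVV}. Its proof adapts the method of witnesses from smoothed analysis \cite{RT,MO}, together with the residue fingerprints of \cite{KR}.

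Read a word of length $m$ as an integer in base $A$. For $m,r\ge1$ and $0\le s<r$, let $\phi_{m,r,s}$ be the indicator function of the set of $x$ with $x_0\dots x_{m-1}\equiv s\pmod r$. We call it a \emph{test} of level $m$ and modulus $r$. Define
$$
G=\sum_{m,r\ge1}\frac{\theta^m}{m^2r^2}\sum_{s=0}^{r-1}\zeta_{m,r,s}\,\phi_{m,r,s},
$$
where the vectors $\zeta_{m,r,s}$ are independent and uniform in $[-1,1]^d$. The inner sum has norm at most $3\sqrt d\,\theta^{-m}$. So the series converges in $C^\alpha(X,\R^d)$, uniformly in $\zeta$, and the law of $G$ has compact support.

Let $\mathcal D_Q$ be the set of measures $\frac1q(\delta_{x_1}+\dots+\delta_{x_q})$ with $q\le Q$, repetitions being allowed. On $\mathcal D_Q$ the integral of a test takes at most $2Q^2$ values, and distinct values differ by at least $Q^{-2}$.

Write $\mu\sim_m\nu$ if $\mu$ and $\nu$ agree on all cylinders of length $m$. Let $\rho_n(\mu,\nu)=\theta^m$, where $m\le n$ is least with $\mu\not\sim_m\nu$, and let $\rho_n(\mu,\nu)=\theta^n$ if $\mu\sim_n\nu$. For a finite set $\cS\subset\mathcal D_Q$, put
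$$
\Opt_n(f,\cS,\eps)=\{\mu\in\cS:\ \nu(f)\le\mu(f)+\eps\rho_n(\mu,\nu)\text{ for all }\nu\in\cS\}.
$$
We have $\rho_n\ge\theta^n$, and $|\mu(g)-\nu(g)|\le\theta^{-1}|g|_\theta\,\rho_n(\mu,\nu)$ for every $g$. Therefore, for $\mu\in\cS$,
\begin{gather}
\mu(f)\ge\max_{\nu\in\cS}\nu(f)-\eps\theta^n\ \Longrightarrow\ \mu\in\Opt_n(f,\cS,\eps),\label{near}\\
\Opt_n(f,\cS,\eps)\subset\Opt_n\big(g,\cS,\eps+\theta^{-1}|f-g|_\theta\big).\label{move}
\end{gather}
We say that $\Opt_n(f,\cS,\eps)$ is \emph{$k$-determined} if there is a set of at most $k$ tests such that any two of its elements which agree on these tests are $\sim_n$-equivalent.

\begin{lemma}\label{isolation}
Let $F_0\in C^\alpha(X,\R^d)$, $F=F_0+G$, $k\ge1$ and $\gamma_k=4k^2+7k$. There is $C$ such that the following hold for all $n,Q\ge1$, all $\eps>0$ and all finite $\cS\subset\mathcal D_Q$.
\begin{enumerate}
\item For each $v\in\Sph$, the probability that $\Opt_n(v\cdot F,\cS,\eps)$ is not $(k-1)$-determined is at most $C(nQ)^{\gamma_k}\eps^k$.
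\item If $\eps\le1$, the probability that this happens for some $v\in\Sph$ is at most $C(nQ)^{\gamma_k}\eps^{k-d+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The norm of $F$ is bounded independently of $\zeta$. So (2) follows from (1) and \eqref{move}, by taking an $\eps$-dense subset of $\Sph$ with $O(\eps^{-(d-1)})$ points. To prove (1), put $f=v\cdot F$, and call the elements of $\Opt_n(f,\cS,\eps)$ \emph{good}.

\emph{Step 1: a short list of tests.} Let $r_0=2AnQ$. List the tests of level at most $n$ and modulus at most $r_0$ as $\phi_1,\dots,\phi_J$, with non-decreasing levels $m_1\le\dots\le m_J$. Then $J\le nr_0^2$. For $\mu,\nu\in\cS$, let $j(\mu,\nu)$ be the least $j$ with $\mu(\phi_j)\ne\nu(\phi_j)$, or $\infty$ if there is none. Put $\omega_j=\theta^{m_j}$ and $\omega_\infty=\theta^n$. We claim that
$$\rho_n(\mu,\nu)=\omega_{j(\mu,\nu)} .$$
It suffices to show that if $\mu[w]\ne\nu[w]$ for a word $w$ of length $m\le n$, then a listed test of level $m$ separates $\mu$ from $\nu$. Multiply the integers $|w-w'|$ over the words $w'\ne w$ of length $m$ charged by $\mu+\nu$. The product is less than $A^{2Qn}\le2^{r_0-1}\le\operatorname{lcm}(1,\dots,r_0)$. So some $r\le r_0$ divides none of the factors, and the residue class of $w$ modulo $r$ gives the required test.

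\emph{Step 2: witnesses.} Call $j\le J$ a \emph{branching index} if $j=j(\mu,\nu)$ for two good measures. Two good measures that agree on the tests of all branching indices agree on the whole list, and so are $\sim_n$-equivalent. Hence, on the event in (1), there are at least $k$ branching indices. Let $I=\{j_1<\dots<j_k\}$ consist of the first $k$ of them. Choose good $\mu_i,\nu_i$ with $j(\mu_i,\nu_i)=j_i$. The \emph{witness} consists of $I$ and the numbers $\mu_i(\phi_j),\nu_i(\phi_j)$ for $i\le k$ and $j\in I$. There are at most $J^k(2Q^2)^{2k^2}$ possible witnesses.

\emph{Step 3: reconstruction.} For $\mu\in\cS$, let $\hat\mu$ maximize the integral of $f$ among the elements of $\cS$ that agree with $\mu$ on $\phi_j$ for all $j\in I$. Ties are broken by a fixed order on $\cS$. We claim that if $\mu$ is good, then $j(\hat\mu,\mu)>j_k$.

Suppose instead that $j=j(\hat\mu,\mu)\le j_k$. Note that $j\notin I$. Let $\mathcal C$ be the set of elements of $\cS$ that agree with $\hat\mu$ on $\phi_1,\dots,\phi_j$, and let $\mu^*$ maximize the integral of $f$ on $\mathcal C$. Then $\mu^*(f)\ge\hat\mu(f)\ge\mu(f)$ and $j(\mu^*,\mu)=j$. If $\nu\in\cS\setminus\mathcal C$, then $j(\nu,\mu^*)\le j$, and so $j(\nu,\mu)\ge j(\nu,\mu^*)$. Therefore
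$$
\nu(f)\le\mu(f)+\eps\rho_n(\mu,\nu)\le\mu^*(f)+\eps\rho_n(\mu^*,\nu).
$$
For $\nu\in\mathcal C$ we have $\nu(f)\le\mu^*(f)$. So $\mu^*$ is good, and $j$ is a branching index. This contradicts the choice of $I$ and proves the claim.

The claim gives $j(\hat\nu_i,\mu_i)=j_i$. Hence $\hat\nu_i(f)\le\mu_i(f)+\eps\omega_{j_i}\le\hat\mu_i(f)+\eps\omega_{j_i}$. By symmetry,
\begin{equation}\label{slabs}
|\hat\mu_i(f)-\hat\nu_i(f)|\le\eps\omega_{j_i}\qquad(i=1,\dots,k).
\end{equation}

\emph{Step 4: the probability of a witness.} Let $\zeta_j$ be the random vector attached to $\phi_j$, and put $\xi_j=v\cdot\zeta_j$. These variables are independent, with densities at most $\sqrt d/2$. Fix a possible witness, and condition on all the random vectors except $\zeta_j$, $j\in I$. The measures $\hat\mu_i,\hat\nu_i$ are now fixed: the witness specifies the sets over which they maximize, and on each such set the remaining variables only add a constant to the integral of $f$.

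So $\hat\mu_i(f)-\hat\nu_i(f)$ is an affine function of $\xi_{j_1},\dots,\xi_{j_k}$. It does not involve $\xi_{j_l}$ for $l<i$, and the coefficient of $\xi_{j_i}$ has absolute value at least $\omega_{j_i}(nr_0Q)^{-2}$. Integrating successively in $\xi_{j_1},\dots,\xi_{j_k}$, we find that \eqref{slabs} has probability at most $(\sqrt d\,\eps\,n^2r_0^2Q^2)^k$. Summing over the witnesses proves (1).
\end{proof}

We apply the lemma to two kinds of sets. The first is $\cP_Q=\mathcal D_Q\cap\cM_T$. It is finite, because all atoms of its elements have period at most $Q$. For the second, fix a point $x_u$ in each non-empty cylinder $[u]$, and put
$$
\cS(u,u',L)=\Big\{\frac1L\sum_{i<L}\delta_{T^iy}:\ y\in[u],\ T^Ly=x_{u'}\Big\}.
$$
Let $\gamma=\gamma_d+2$, and fix $k_0$ with $A^4\theta^{(k_0-d+1)/2}<1$.

\begin{prop}\label{typical}
A prevalent $F\in C^\alpha(X,\R^d)$ has the following properties.
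\begin{enumerate}
\item[(T1)] For all large $n$, all $Q\ge1$ and all $v$, the set $\Opt_n(v\cdot F,\cP_Q,(nQ)^{-\gamma})$ is $(d-1)$-determined.
\item[(T2)] For all large $n$, all words $u,u'$ of $X$ of length $2n$, all $L\le n^2$ and all $v$, the set $\Opt_n(v\cdot F,\cS(u,u',L),\theta^{n/2})$ is $k_0$-determined.
\item[(T3)] Let $\Sigma_\ell$ be the set of $v$ such that $\Opt_n(v\cdot F,\cP_{\ell^3},\ell\theta^\ell)$ fails to be $0$-determined for some $n\le\ell^2$. Then $\sigma(\Sigma_\ell)\le\ell^{60}\theta^\ell$ for all large $\ell$.
\end{enumerate}
\end{prop}

\begin{proof}
A given $\mu$ belongs to $\Opt_n(v\cdot F,\cS,\eps)$ for a closed set of pairs $(F,v)$. So failure to be $k$-determined is a closed condition on $(F,v)$. As $\Sph$ is compact, the three properties define Borel sets.

Let $F=F_0+G$ with $F_0$ arbitrary. By Lemma \ref{isolation}(2), property (T1) fails at $(n,Q)$ with probability at most $C(nQ)^{-2}$, and (T2) fails at $n$ with exponentially small probability. By Lemma \ref{isolation}(1) with $\gamma_1=11$ and Fubini's theorem, $\sigma(\Sigma_\ell)$ has expectation at most $C\ell^{58}\theta^\ell$. So (T3) fails at $\ell$ with probability at most $C\ell^{-2}$. By the Borel--Cantelli lemma, $F$ has all three properties almost surely.
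\end{proof}

\section{Counting Lemma}\label{count}

Let $M$ be any non-empty closed set of sequences with $TM=M$. We drop $M$ from the notation. There is a linear map $\pi:Z_{n+1}\to Z_n$, given by
$$(\pi\eta)(w)=\sum_c\eta(wc)=\sum_a\eta(aw).$$
Let $\rk(n,\ell)$ be the rank of $\pi^\ell:Z_{n+\ell}\to Z_n$. We want to compare it with $\dim Z_n$.

As in the theory of bispecial words \cite{Ca}, consider the \emph{extension graph} $\mathcal E(w)$ of a word $w$ of $M$. It is bipartite, with a left vertex $a$ for each word $aw$ of $M$, a right vertex $c$ for each word $wc$, and an edge joining $a$ to $c$ for each word $awc$. It has no isolated vertices. Put
$$D(j)=\sum_{w\in\cL_j}\big(\sharp\{\text{components of }\mathcal E(w)\}-1\big).$$

\begin{lemma}\label{lift}
For $n,\ell\ge1$ we have $\displaystyle\dim Z_n\le\rk(n,\ell)+\sum_{j=n-1}^{n+\ell-2}D(j)$.
\end{lemma}

\begin{proof}
A circulation $\eta\in Z_n$ lies in $\pi(Z_{n+1})$ if and only if, for each $w\in\cL_{n-1}$, the edges of $\mathcal E(w)$ can be given real weights with sum $\eta(aw)$ at each left vertex $a$ and sum $\eta(wc)$ at each right vertex $c$. This is possible exactly when the left and right totals agree on every component, as one sees using a spanning forest. The sum of these conditions over the components of $\mathcal E(w)$ holds because $\eta$ is a circulation. So $\pi(Z_{n+1})$ has codimension at most $D(n-1)$. The codimension of the image is subadditive under composition.
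\end{proof}

The next estimate is a version for subshifts of the charging argument that Kempa and Kociumaka \cite{KK} used to count runs in the Burrows--Wheeler transform.

\begin{lemma}\label{counting}
For $1\le W\le n$ we have $\displaystyle\sum_{j=n}^{n+W-1}D(j)\le\frac{2\,p(n+2W)\log_2p(W)}{W}$.
\end{lemma}

\begin{proof}
A \emph{gap} is a triple $(w,c,c')$, where $n\le|w|<n+W$ and $c<c'$ are consecutive right vertices of $\mathcal E(w)$ lying in different components. The sum in the statement is at most the number of gaps. Given a gap, let $x$ be the lexicographically largest point of $M\cap[wc]$, and let $x'$ be the smallest point of $M\cap[wc']$. Choose letters $a,a'$ with $ax,a'x'\in M$. Since $c$ and $c'$ lie in different components, $a\ne a'$.

Let $\tau(s)$ be the number of words in $\cL_W$ that end with $s$. For $0\le i<W$, let $w_i$ be the prefix of $w$ of length $i$. Then $\tau(aw_i)+\tau(a'w_i)\le\tau(w_i)$. If $\tau(aw_i)\le\tau(w_i)/2$, choose a word $y$ of length $W-i$, ending in $a$, with $yx\in M$. Let $z$ be the prefix of $yx$ of length $n+2W$, and assign the label $(z,i,+)$ to the gap and the index $i$. Otherwise $\tau(a'w_i)\le\tau(w_i)/2$. We then do the same with $a'$ and $x'$, and assign the label $(z,i,-)$.

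A label determines its gap. Indeed, $(z,i,+)$ gives a prefix of $x$ of length at least $n+W>|w|$. By the maximality of $x$, the letter $c$ that follows $w$ is the last letter of this prefix which is not the largest possible continuation in $M$ of the part of $x$ before it. This recovers $w$ and $c$, and hence $c'$. The other sign is symmetric.

It remains to count the labels. Fix $z$, and let $s_i$ be the suffix of length $i$ of the word formed by its first $W$ letters. Then $p(W)=\tau(s_0)\ge\dots\ge\tau(s_W)=1$. If $(z,i,\pm)$ is a label, then $\tau(s_{i+1})\le\tau(s_i)/2$, and this holds for at most $\log_2p(W)$ indices $i$. So there are at most $2p(n+2W)\log_2p(W)$ labels, and each gap uses $W$ of them.
\end{proof}

\section{Proof of the main result}\label{proof}

In Lemmas \ref{rough}--\ref{corners} we fix a potential $F$ satisfying (T1)--(T3). We let $M$ be a ground set of $f=v\cdot F$, where $v\in\Sph$, and write $p(n)=p(M,n)$. Constants $C$ may change from line to line. Neither they nor the meaning of ``large'' depend on $v$ or $M$.

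We begin with a rough bound. Word frequencies are used to a similar end in \cite{HKL}.

\begin{lemma}\label{rough}
We have $\log p(n)\le Cn^{1/12}$.
\end{lemma}

\begin{proof}
Let $B=2^{13}$, let $n\ge B$ be large, and put $L=Bn$. Fix $u,u'\in\cL_{2n}(M)$. Given a word $z\in\cL_{L+2n}(M)$ with prefix $u$ and suffix $u'$, put $y=z_0\dots z_{L-1}x_{u'}$, and let $\mu_y$ be the corresponding element of $\cS=\cS(u,u',L)$. For every $\mu_{y'}\in\cS$ we have
$$
\mu_{y'}(f)=\beta(f)+\mu_{y'}(\bar f)+\frac{h(x_{u'})-h(y')}{L},
$$
with $\mu_{y'}(\bar f)\le0$ and $|h(y')-h(y)|\le C\theta^{2n}$. Moreover $\mu_y(\bar f)\ge-C\theta^{2n}$, because each $T^iy$ with $i<L$ shares $2n$ letters with a point of $M$. By \eqref{near}, $\mu_y\in\Opt_n(f,\cS,\theta^{n/2})$.

By (T2), the measures $\mu_y$ fall into at most $(L+1)^{k_0}$ classes of $\sim_n$. A class charges at most $L$ words of length $n$, and $z_0\dots z_{L-1}$ is a concatenation of $B$ of them. Summing over $u$ and $u'$, we get
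$$p(Bn)\le p(2n)^2(L+1)^{k_0}L^B .$$
So $a_j=\log p(2^{12j})$ satisfies $a_{j+1}\le2a_j+Cj$ for large $j$. Since also $p(n)\le A^n$, this gives $a_j\le C2^j$. The lemma follows because $p$ is non-decreasing.
\end{proof}

\begin{lemma}\label{rank}
There is $C_1$ such that $\ell(n)=\lceil C_1\log(np(2n))\rceil$ satisfies $\rk(n,\ell(n))\le d$ for all large $n$.
\end{lemma}

\begin{proof}
Whatever $C_1$ is, Lemma \ref{rough} gives $\ell=\ell(n)\le n$ for large $n$. Put $P=p(2n)$, and suppose that $\rk(n,\ell)>d$. Apply Lemma \ref{closing} to $\cG_{n+\ell}$. The map $\pi^\ell$ sends a cycle of length $q$, with periodic measure $\mu$, to the vector $(q\mu[w])_{w\in\cL_n}$. So we obtain periodic measures $\mu_0,\dots,\mu_d$, of periods $q_i\le P$, whose vectors $(\mu_i[w])_{w\in\cL_n}$ are linearly independent, and such that $\mu_i(f)\ge\beta(f)-C\theta^{n+\ell}$.

Let $\Gamma=((d+2)P)^d+1$ and $Q=(d+1)\Gamma P$. For $t\in\{1,\dots,\Gamma\}^{d+1}$, the measure $\nu_t=\sum_it_iq_i\mu_i$ is a sum of at most $Q$ Dirac masses. Its normalization lies in $\cP_Q$, and gives $f$ an integral of at least $\beta(f)-C\theta^{n+\ell}$. Since $\log Q\le C\log(2P)$, we can choose $C_1$ so that $C\theta^\ell\le(nQ)^{-\gamma}$. By \eqref{near}, all these normalizations belong to $\Opt_n(f,\cP_Q,(nQ)^{-\gamma})$.

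Take the at most $d-1$ tests given by (T1). The total mass of $\nu_t$ and the integrals of these tests are integers in $[0,Q]$. Now
$$(Q+1)^d\le((d+2)\Gamma P)^d<\Gamma^{d+1},$$
so these integers coincide for two different vectors $t$ and $t'$. Then $\nu_t$ and $\nu_{t'}$ agree on all cylinders of length $n$, contradicting linear independence.
\end{proof}

Combining \eqref{euler} with Lemmas \ref{lift} and \ref{rank}, we obtain for all large $n$
\begin{equation}\label{key}
p(n)-p(n-1)+\kappa_n\le d+\sum_{j=n-1}^{n+\ell(n)-2}D(j).
\end{equation}

\begin{lemma}\label{linear}
For all $N\ge2$,
\begin{equation}\label{refined}
\sum_{j\le N}D(j)\le C(\log N)^2,\qquad p(N)+\sum_{n=1}^N\kappa_n\le dN+C(\log N)^3 .
\end{equation}
\end{lemma}

\begin{proof}
We first show that $p(n)\le Cn$. Let $i$ be large, $m=i^3$ and $W=(i+1)^3-i^3$. The function $\ell(\cdot)$ is non-decreasing. By Lemma \ref{rough}, both $\ell(2m)$ and $\log p(W)$ are at most $Ci^{1/4}$. In particular $\ell(2m)\le W\le m$. Sum \eqref{key} over $m<n\le m+W$. Only terms $D(j)$ with $m\le j<m+2W$ appear, each at most $\ell(2m)$ times. Apply Lemma \ref{counting} at $m$ and at $m+W$, and note that $m+3W\le(i+3)^3$. This gives
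$$
p((i+1)^3)\le p(i^3)+(d-1)W+Ci^{-3/2}\,p((i+3)^3).
$$
Hence $z_i=\max\{d,\,p(i^3)/i^3\}$ satisfies $z_{i+1}\le z_i+Ci^{-3/2}z_{i+3}$ for all $i$ from some $i_0$ on. Put $z_i^*=\sup_{t\ge0}2^{-t}z_{i+t}$. Lemma \ref{rough} gives $z_{i_0}^*\le C$, and the recursion gives
$$z_{i+1}^*\le(1+8Ci^{-3/2})\,z_i^*\qquad(i\ge i_0).$$
The product of these factors converges. So $z_i$ is bounded, and $p(n)\le Cn$.

It follows that $\ell(n)\le C\log n$ for $n\ge2$. Lemma \ref{counting} with $W=n$ now gives $\sum_{j=n}^{2n-1}D(j)\le C\log(2n)$. Summing over powers of two proves the first inequality. Summing \eqref{key} up to $N$ proves the second, since each $D(j)$ appears at most $C\log N$ times and the small values of $n$ contribute a constant.
\end{proof}

\begin{lemma}\label{union}
The total number of words of length $n$ in the ground sets of all the functions $v\cdot F$ is at most $Cn^{(3\gamma+4)(d-1)+2}$.
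\end{lemma}

\begin{proof}
Let $n$ be large, $Q=n^2$ and $\eps=(nQ)^{-\gamma}$. Choose $V\subset\Sph$, with at most $C\eps^{-(d-1)}$ points, so that each $v$ has some $v'\in V$ with $|(v-v')\cdot F|_\theta\le\theta\eps/2$. A word $w\in\cL_n(M)$ begins an edge of a simple directed cycle of $\cG_{2n}(M)$. By Lemmas \ref{closing} and \ref{linear}, it is charged by some $\mu\in\cP_Q$ with $\mu(f)\ge\beta(f)-C\theta^{2n}$. By \eqref{near} and \eqref{move}, $\mu\in\Opt_n(v'\cdot F,\cP_Q,\eps)$. By (T1), this set meets at most $(2Q^2)^{d-1}$ classes of $\sim_n$, and each class charges at most $Q$ words of length $n$. Multiply by $\sharp V$.
\end{proof}

\begin{lemma}\label{corners}
For large $\ell$ we have $B_{\theta^\ell}(\Sigma)\subset\Sigma_\ell$.
\end{lemma}

\begin{proof}
Let $v\in\Sigma$ and $M=M_v$. If $\dim Z_n=1$ for some $n$, then $\cG_n$ is a single cycle and $M$ is a periodic orbit. So $\dim Z_n\ge2$ for all $n$. If $\rk(n,\ell)\le1$ for all $n\le\ell^2$, then Lemma \ref{lift} and \eqref{refined} give
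$$\ell^2\le\sum_{n\le\ell^2}(\dim Z_n-1)\le\ell\sum_{j\le2\ell^2}D(j)\le C\ell(\log\ell)^2,$$
which is false for large $\ell$. Hence $\rk(n,\ell)\ge2$ for some $n\le\ell^2$. Lemma \ref{closing} yields two periodic measures $\mu\not\sim_n\nu$, of periods at most $p(2\ell^2)\le\ell^3$, whose integrals of $f$ are at least $\beta(f)-C\theta^{n+\ell}$. If $|v'-v|\le\theta^\ell$ and $\ell$ is large, then \eqref{near} and \eqref{move} put both in $\Opt_n(v'\cdot F,\cP_{\ell^3},\ell\theta^\ell)$. So $v'\in\Sigma_\ell$.
\end{proof}

Following \cite{PM}, we say that $F$ has the \emph{uniqueness property} if each point of $\partial R(F)$ comes from only one invariant measure. The next result needs no hypothesis on the dynamics. For $d=1$ its prevalence part is due to Morris \cite{Mo}. We use the theorem of Ewald, Larman and Rogers \cite{ELR}: the directions of the line segments contained in the boundary of a compact convex subset of $\R^{d+1}$ form a null subset of the sphere. (For a set with empty interior this is obvious.)

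\begin{prop}\label{unique}
Let $(X,T)$ be any topological dynamical system, and let $V$ be a Banach space embedded continuously and densely in $C(X)$. The uniqueness property is both prevalent and generic in $V^d$.
\end{prop}

\begin{proof}
For $\psi\in V$ and $j\ge1$, let $S(\psi,j)$ be the set of $F$ for which there are $v\in\Sph$ and maximizing measures $\mu,\nu$ of $v\cdot F$ with $\mu(F)=\nu(F)$ and $|\mu(\psi)-\nu(\psi)|\ge1/j$. This set is closed, by compactness of $\Sph$ and $\cM_T$. Countably many of these sets cover the potentials without the uniqueness property. A closed shy set is nowhere dense, so it suffices to show that $S(\psi,j)$ is shy.

Fix $F$, and suppose that $F+\psi w\in S(\psi,j)$, where $w\in\R^d$. The corresponding measures $\mu,\nu$ give two distinct points of the rotation set of $(F,\psi)$ in $\R^{d+1}$. Both maximize the non-zero functional $(v,v\cdot w)$, and their difference is parallel to $(-w,1)$. So $(-w,1)$ is the direction of a segment in the boundary of this rotation set. By \cite{ELR}, such $w$ form a Lebesgue null set. Thus the law of $\psi w$, for $w$ uniform in a cube, shows that $S(\psi,j)$ is shy.
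\end{proof}

If $F$ has the uniqueness property, integration of $F$ maps the maximizing measures of $v\cdot F$ affinely and injectively onto a face of dimension at most $d-1$. Distinct ergodic measures are linearly independent. So at most $d$ of them are maximizing, and the face is a simplex.

The last lemma reduces the circle to the symbolic case.

\begin{lemma}\label{circle}
Let $Tx=bx$ on $\R/\Z$. There are closed sets $Y_j$, $j\ge2$, with $TY_j\subset Y_j$, such that:
\begin{enumerate}
\item each $Y_j$ is bi-Lipschitz conjugate to an SFT, and some $Y_j$ has positive entropy;
\item if $F\in C^\alpha(\R/\Z,\R^d)$ has the uniqueness property, then $E(F)\subset Y_j$ for some $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda_j$ be the set of points whose forward orbit misses at least one of the open arcs $(i/j,(i+1)/j)$. It is closed, forward invariant and nowhere dense. Cover it by the interiors of finitely many disjoint closed arcs of length less than $1/(2b)$. Consider the points whose orbits stay in these arcs, together with their itineraries. If two itineraries agree in their first $m$ symbols, then $\dist(T^mx,T^my)=b^m\dist(x,y)$. If they differ in the next symbol, this distance is bounded below by the gaps between the arcs. So the itinerary map is bi-Lipschitz, for $\theta_0=1/b$.

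Take the SFT of sequences $\omega$ all of whose words of length $N$ occur in itineraries of $\Lambda_j$. Given such an $\omega$, choose $x_i\in\Lambda_j$ with itinerary beginning $\omega_i\dots\omega_{i+N-1}$. Then $\dist(Tx_i,x_{i+1})\le b^{1-N}$, so a true orbit stays within $b^{1-N}$ of $(x_i)$. If $N$ is large, this orbit has itinerary $\omega$. Let $Y_j\supset\Lambda_j$ be the set of points with itinerary in this SFT. The set $Y_{b^3}$ contains every point with a base $b$ expansion avoiding $000$, so it has positive entropy.

If (2) fails, there are directions $v_j$ such that $M_{v_j}$ meets all the arcs $(i/j,(i+1)/j)$. The functions $\bar f_j$ given by Lemma \ref{mane} for $f_j=v_j\cdot F$ are uniformly H\"older and vanish on $M_{v_j}$, so they tend to zero uniformly. For a limit point $v$ of $(v_j)$, every invariant measure therefore maximizes $v\cdot F$. But at most $d$ ergodic measures do.
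\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X$ be an SFT. By Propositions \ref{typical} and \ref{unique}, a prevalent $F$ satisfies (T1)--(T3) and part (4). Part (1) follows from \eqref{refined}, since $\kappa_n\ge1$. Part (2) follows from Lemma \ref{union}. Lemma \ref{corners} and (T3) give $\sigma(B_{\theta^\ell}(\Sigma))\le\ell^{60}\theta^\ell$ for large $\ell$, which implies the estimate in (3). Off $\overline\Sigma$ the maximizing measure of $v\cdot F$ is unique, so it depends continuously on $v$. It takes only countably many values, so it is locally constant. This completes (3).

Now let $X$ be the circle. Restriction from $C^\alpha(X,\R^d)$ to $C^\alpha(Y_j,\R^d)$ has a bounded linear right inverse, given by affine interpolation on the complementary arcs. Hence a prevalent $F$ has the uniqueness property, and all its restrictions $F|_{Y_j}$ lie in the prevalent sets just found. Choose $j$ with $E(F)\subset Y_j$. Then $F$ and $F|_{Y_j}$ have the same maximizing measures in every direction, and therefore the same rotation set. So the conclusions pass to $F$.
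\end{proof}

For the planar case we need four facts about subshifts. An infinite subshift has strictly increasing complexity, so $p(n)\ge n+1$ (Morse--Hedlund). If a bi-infinite sequence is eventually periodic in neither direction and its orbit closure is not minimal, then $\limsup p(n)/n\ge3/2$ \cite{OP}. A minimal subshift with $\limsup p(n)/n<3$ is uniquely ergodic \cite{Bos}. If moreover $\limsup p(n)/n<4/3$, it is measurably isomorphic to a rotation of a compact abelian group \cite{CP}. The last three apply here through the natural extension, which has the same words and, as the entropy is zero, is measurably isomorphic to the one-sided system.

\begin{proof}[Proof of Corollary \ref{planar}]
As above, we may assume that $X$ is an SFT. The set $M=M_v$ is the union of the supports of at most two ergodic measures. Each support is minimal: either it is a periodic orbit, or \cite{OP} applies to a typical sequence for the measure. If there are two different supports, they are disjoint, so $\kappa_n\ge2$ for all large $n$. Then \eqref{refined} gives $p(n)=O(\log^3n)$, so $M$ is finite and (b) holds. Otherwise $M$ is minimal, and the facts above give (a) or (c).

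In case (c), the increments $p(n)-p(n-1)$ are positive, and they equal $1$ infinitely often. If they are not eventually $1$, there are arbitrarily large $n$ with
$$p(n)-p(n-1)=1<p(n+1)-p(n).$$
For such an $n$, exactly one word of length $n-1$ has two left extensions, and exactly one has two right extensions. These are the same word $w$. Otherwise the extension graphs of all words of length $n-1$ would be stars, and counting their edges would give $p(n+1)=2p(n)-p(n-1)$. By \eqref{key} at $n+1$, some word $w'$ with $n\le|w'|<n+\ell(n+1)$ has a disconnected extension graph. It has at least two extensions on each side, so it begins and ends with $w$. Therefore it has period $|w'|-|w|\le\ell(n+1)\le C\log|w'|$.
\end{proof}

\section{Genericity and sharpness}

In this section $(X,T)$ is any of the systems in Theorem \ref{main}. We use the standard device of penalizing the distance to a subsystem.

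\begin{lemma}\label{penalty}
Let $Y\subset X$ be closed, forward invariant and bi-Lipschitz conjugate to an SFT, and put $\psi_Y=\dist(\cdot,Y)^\alpha$. There is $K_Y$ such that, whenever $g\in C^\alpha(X)$ and $K>K_Y\|g\|$, the maximizing measures of $g-K\psi_Y$ are exactly those of $g|_Y$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{mane} to $g|_Y$, and extend $h$ to $X$ with the same H\"older constant. Comparing each point with a nearest point of $Y$ gives $g+h-h\circ T\le\beta(g|_Y)+K_Y\|g\|\psi_Y$ on $X$. So $\mu(g-K\psi_Y)<\beta(g|_Y)$ for every $\mu\in\cM_T$ that is not supported on $Y$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
Part (4) is generic by Proposition \ref{unique}. For the two statements on complexity we may assume, by Lemma \ref{circle}, that $X$ is an SFT. Let $\mathfrak L_n(F)$ be the finite collection of the sets $\cL_n(M)$, where $M$ runs over the ground sets of all the functions $v\cdot F$.

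We claim that $\mathfrak L_n(F')\subset\mathfrak L_n(F)$ for all $F'$ close to $F$. Indeed, let $F_i\to F$, and let $M_i$ be a ground set of $v_i\cdot F_i$, with function $h_i$. Along a subsequence, $v_i\to v$, the $h_i$ converge uniformly, and $M_i\to M$ in the Hausdorff metric. For each $m$ we eventually have $\cL_m(M_i)=\cL_m(M)$, and \eqref{subaction} passes to the limit. So $M$ is a ground set of $v\cdot F$, which proves the claim.

Hence the largest cardinality $P_n(F)$ of a member of $\mathfrak L_n(F)$, and the cardinality $U_n(F)$ of the union of its members, are upper semicontinuous in $F$. The conditions
$$\liminf_n P_n(F)/n\le d-1,\qquad\inf_n\tfrac1n\log U_n(F)=0$$
therefore define a $G_\delta$ set. It is dense by Lemmas \ref{linear} and \ref{union}.

For the corners we argue as in \cite{GSZ}. Given a periodic orbit $\Orbit$, let $\mathcal K_\Orbit$ be the closed convex cone of H\"older functions maximized by its invariant measure. By Lemma \ref{penalty}, $-\psi_\Orbit$ is an interior point. So each line parallel to $\psi_\Orbit$ meets $\partial\mathcal K_\Orbit$ at most once. Perturb $F$ by $\psi_\Orbit w$, with $w$ uniform in a cube. Fubini's theorem shows that, for a prevalent $F$, almost no $v$ has $v\cdot F\in\partial\mathcal K_\Orbit$. Let $\mathcal U$ be the union of the interiors of these countably many cones. By Theorem \ref{main}(3), the function $F\mapsto\sigma\{v:v\cdot F\in\mathcal U\}$ equals $1$ on a prevalent set. It is lower semicontinuous, so it equals $1$ on a dense $G_\delta$ set. Finally, $v\cdot F\in\mathcal U$ implies that $v$ exposes a periodic corner.
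\end{proof}

We turn to Theorem \ref{sharp}. For $F=(f_0,\dots,f_{d-1})$ and $t$ in the closed unit ball $\mathbb B$ of $\R^{d-1}$, put $F_t=f_0+\sum_{a=1}^{d-1}t_af_a$. Then $M(F_t)=M_v$ for $v$ proportional to $(1,t)$. The next proof uses an exchange argument, as in Aubry--Mather theory, to force an order condition of the kind that characterizes interval exchanges \cite{FZ}.

\begin{lemma}\label{iet}
Let $X$ be the full shift on $\{1,\dots,d\}$, with $d\ge2$ and $\theta\le1/(2d)$. For every $F$ in a non-empty open subset of $C^\alpha(X,\R^d)$, there is $t\in\mathbb B$ with $p(M(F_t),n)\ge(d-1)n+1$ for all $n$.
\end{lemma}

\begin{proof}
Let $H(x)=\sum_{j\ge0}\theta^jx_j$. If $x<x'$ lexicographically, with first difference at index $m$, then $H(x')-H(x)\ge\theta^m/2$. Put $g(x)=-x_0H(Tx)$. Fix a positive probability vector $\lambda\in\R^d$ with rationally independent entries, and let $\chi=(1_{[a]}-\lambda_a)_{a=1}^{d-1}$. Put $c=\min_a\lambda_a/d$, and choose $K$ with $Kc>2\|g\|_\infty+1$. Let $F$ be so close to $(g,K\chi)$ that
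$$F_t=g+K\,t\cdot\chi+\psi_t,\qquad\|\psi_t\|<\tfrac18\quad\text{for all }t\in\mathbb B .$$

\emph{Step 1: an order condition.} We claim that, for every $t\in\mathbb B$,
\begin{equation}\label{order}
ax,\ a'x'\in M(F_t)\ \text{ and }\ a<a'\quad\Longrightarrow\quad x\ge x' .
\end{equation}
Suppose that $x<x'$, with first difference at index $m$. Choose letters $a_1=a,a_2,\dots$ and $a_1'=a',a_2',\dots$ such that the words $u_i=a_i\dots a_1$ and $u_i'=a_i'\dots a_1'$ satisfy $u_ix,\,u_i'x'\in M(F_t)$. For a H\"older function $f$ define
$$
\Delta(f)=\sum_{i\ge1}\big[f(u_ix)-f(u_ix')-f(u_i'x)+f(u_i'x')\big].
$$
Then $|\Delta(f)|\le2|f|_\theta\,\theta^m$. The functional $\Delta$ vanishes on functions of the first letter and, by telescoping, on H\"older coboundaries. So $\Delta(F_t)=\Delta(\bar F_t)\ge0$, since $\bar F_t$ is non-positive and vanishes on $M(F_t)$. On the other hand,
$$
\Delta(g)=-\Big(\sum_{i\ge1}\theta^{i-1}(a_i'-a_i)\Big)\big(H(x')-H(x)\big)\le-\frac{\theta^m}4 .
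$$
Hence $\Delta(F_t)=\Delta(g)+\Delta(\psi_t)<0$, a contradiction.

\emph{Step 2: choice of $t$.} If $|t|=1$, some Bernoulli measure gives $\chi$ the integral $ct$. By the choice of $K$, every maximizing measure $\mu$ of $F_t$ then has $t\cdot\mu(\chi)>0$. Now send $(t,\mu)\in\mathbb B\times\cM_T$ to the set of pairs $(t',\mu')$ such that $t'$ minimizes $t'\cdot\mu(\chi)$ on $\mathbb B$ and $\mu'$ is maximizing for $F_t$. This correspondence has closed graph and non-empty convex values. By the Kakutani--Fan--Glicksberg theorem it has a fixed point $(t,\mu)$. If $\mu(\chi)\ne0$, then $|t|=1$ and $t\cdot\mu(\chi)<0$, which is impossible. So $\mu$ is maximizing for $F_t$, and $\mu[a]=\lambda_a$ for all $a$.

\emph{Step 3: identification of $\mu$.} Divide $[0,1)$ into consecutive intervals $I_1,\dots,I_d$ of lengths $\lambda_1,\dots,\lambda_d$. Let $S$ be the interval exchange that puts them in reverse order. Through $H$, the ordered space $X$ is a compact subset of $\R$. So $\mu$ has a quantile function $\Phi:(0,1)\to\operatorname{supp}\mu$. Up to null sets, it is the only non-decreasing map that carries Lebesgue measure to $\mu$, and it maps $I_a$ into $[a]$. The map $T\circ\Phi\circ S^{-1}$ also carries Lebesgue measure to $\mu$. It is non-decreasing on the interior of each $S(I_a)$, and by \eqref{order} it is non-decreasing on the union of these interiors. Therefore $T\circ\Phi=\Phi\circ S$ almost everywhere, and $\mu$ is the distribution of the itineraries of $S$.

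By Keane's theorem \cite{Ke}, an interval exchange with irreducible permutation and rationally independent lengths has discontinuities with infinite and disjoint orbits. So the itineraries of length $n$ divide $[0,1)$ into exactly $(d-1)n+1$ intervals of positive length, and $\mu$ charges that many words.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $Y$ be as in Lemma \ref{penalty}, and let $\mathcal V\subset C^\alpha(Y,\R^d)$ be open and non-empty. Extend an element of $\mathcal V$ to $X$, and subtract a large multiple of $\psi_Y$ from its first coordinate. Every nearby $F$ has $F|_Y\in\mathcal V$, and $F_t$ has the same maximizing measures as $F_t|_Y$ for all $t\in\mathbb B$. So it is enough to find the examples on a subsystem $Y$, with parameters in $\mathbb B$. By Lemma \ref{circle}, we may assume that $X$ is an SFT of positive entropy, in the form fixed in Section \ref{prelim}.

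(1) Positive entropy gives a letter $o$ with two different first return loops $U$ and $V$. These words begin with $o$, contain no other $o$, and can be followed by $o$. For large $N>d$, the blocks
$$B_a=VVU^aVU^{N-a}\qquad(a=1,\dots,d)$$
have a common length $q$ with $\theta^q\le1/(2d)$. Let $Y_0$ be the set of their infinite concatenations. In such a sequence, $VVo$ occurs exactly at the beginnings of blocks. Hence the sets $T^iY_0$, $0\le i<q$, are disjoint, and their union $Y$ is an SFT, determined by its words of length $3q$.

The system $(Y_0,T^q)$ is the full shift of Lemma \ref{iet}, with parameter $\theta^q$. The linear map $F\mapsto F^{(q)}|_{Y_0}$ between the corresponding H\"older spaces is bounded. It is onto, as one sees by extending functions by zero on $Y\setminus Y_0$. Let $\mathcal V$ be the preimage of the open set of Lemma \ref{iet}. The invariant measures on $Y$ are the averages $\frac1q\sum_{i<q}T^i_*\mu_0$ of $T^q$-invariant measures $\mu_0$ on $Y_0$. So for $F\in\mathcal V$ there is $t\in\mathbb B$ with $M(F_t)=\bigcup_{i=1}^qT^i\Omega$, where $\Omega\subset Y_0$ is a subshift of blocks with more than $(d-1)m$ words of $m$ blocks, for every $m$. The first $q(m+1)$ letters of a point of $T^i\Omega$ determine $i$ and $m$ complete blocks. Thus $p(M(F_t),q(m+1))\ge q(d-1)m$, and so $p(M(F_t),n)\ge(d-1)(n-2q)$.

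(2) Let $Y$ be a union of $d$ periodic orbits. Take a potential on $Y$ which is constant on each orbit, with values at the vertices of a $(d-1)$-simplex in $\{0\}\times\R^{d-1}$. For every nearby $F$, the averages over the $d$ orbits are affinely independent and span a hyperplane with normal $(1,t)$, where $t\in\mathbb B$. All $d$ orbits are maximizing for $F_t$, so the simplex spanned by their averages lies in $\partial R(F)$.
\end{proof}

\section{Directions for further research}

\subsection{The error term}
We do not know the true size of the error in Theorem \ref{main}(1). For $d=2$, Corollary \ref{planar} shows that it is bounded on $M_v$ unless $M_v$ is extremely well approximated by periodic orbits.

\begin{qstn}
Is $p(M_v,n)-(d-1)n$ bounded above, for a prevalent $F$ and every $v$?
\end{qstn}

\subsection{The complexity of the whole boundary}
The exponent given by Lemma \ref{union} is much larger than the exponent $3$ of the fish.

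\begin{qstn}
What is the best exponent in Theorem \ref{main}(2)? For $d=2$, does $E(F)$ typically have at most cubic complexity?
\end{qstn}

\subsection{Other spaces and other dynamics}
Lemma \ref{rank} depends on a match between two scales. The error made in closing a word of length $n$ and the amplitude of a test of level $n$ are both $\theta^n$, up to polynomial factors. For $C^r$ potentials with $r>1$, and for maps whose rate of expansion is not constant, these scales differ, and our proof does not apply.

\begin{qstn}
Does the bound $p(M_v,n)\le(d-1)n+o(n)$ hold in every direction for typical smooth potentials over expanding maps?
\end{qstn}

\end{document}
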